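\documentclass{article}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{thm}{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{claim}[thm]{Claim}
\newtheorem{defn}[thm]{Definition}
\newtheorem{cor}[thm]{Corollary}
\newcommand{\bbr}{\mathbb R}
\newcommand{\bbz}{\mathbb Z}
\newcommand{\cala}{\mathcal A}
\newcommand{\calr}{\mathcal R}
\newcommand{\cals}{\mathcal S}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\epsilon}

\title{Maximal averages along a planar vector field that is Lipschitz in one variable}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
Let $v$ be a planar vector field that is Lipschitz in the vertical variable, for instance a measurable field depending only on the horizontal variable. We study the maximal operator over rectangles of all widths in which $v$ has density at least $\delta$. Its $L^2$ norm is $O(\log\frac1\delta)$ and its weak $L^2$ norm is $O(\sqrt{\log\frac1\delta})$, and both bounds are sharp. It is also bounded on $L^p$ for every $p>1$, with norm polynomial in $\frac1\delta$. This proves the conjecture of Lacey and Li on the Lipschitz Kakeya maximal function.
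\end{abstract}

\section{Introduction}

Bateman \cite{B2} proved the $L^2$ bound $(\log\frac1\delta)^{3/2}$ for a maximal operator over rectangles of one fixed width, adapted to a one-variable vector field. He left open the correct exponent and the case of arbitrary widths. We settle both questions, for a class of fields that also contains the Lipschitz fields, and we prove estimates for all $p>1$.

\subsection{Averages over rectangles}

Let $v\colon\bbr^2\to[0,1]$ be a measurable slope field such that, for some $\Lambda\ge0$,
\begin{equation}\label{lip}
|v(x,y)-v(x,y')|\le\Lambda|y-y'|.
\end{equation}
One-variable fields are the case $\Lambda=0$. Given a rectangle $R$ of length $L$ and width $w\le L$, let $V(R)$ be the set of points of $R$ at which $v$ is within $w/2L$ of the slope of the long side. For $0<\delta\le\frac12$, let $\calr_\delta$ consist of all rectangles, of any width, with $50\Lambda L\le1$ and $|V(R)|\ge\delta|R|$. Put
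\[
M_\delta f(z)=\sup_{z\in R\in\calr_\delta}\frac1{|R|}\int_R|f|.
\]

\begin{thm}\label{main}
If $v$ satisfies \eqref{lip}, then, with constants independent of $v$ and $\Lambda$,
\begin{align}
\|M_\delta f\|_{2,\infty}&\lesssim\big(\log\tfrac1\delta\big)^{1/2}\|f\|_2,\label{weak}\\
\|M_\delta f\|_2&\lesssim\big(\log\tfrac1\delta\big)\|f\|_2,\label{strong}\\
\|M_\delta f\|_p&\le C_p\,\delta^{-C_p}\|f\|_p\qquad\text{for every }p>1.\label{lp}
\end{align}
Estimates \eqref{weak} and \eqref{strong} are sharp, even for one-variable fields and rectangles of a single width.
\end{thm}

Lacey and Li \cite{LL1,LL2} introduced this operator for Lipschitz unit vector fields, measuring directions by angle and allowing lengths up to $(100\|v\|_{\rm Lip})^{-1}$. They proved the weak $L^2$ bound $\delta^{-1/2}$, and conjectured a weak $L^p$ bound, polynomial in $\frac1\delta$, for some $p<2$. See \cite{DP} for a recent account.

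\begin{cor}
The conjecture of Lacey and Li holds, for every $p>1$.
\end{cor}

Indeed, rectangles of bounded eccentricity are controlled by the Hardy--Littlewood operator. Sort the others by direction into finitely many short arcs, and rotate so that the arc in question is near slope $\frac12$. On the set where the field points near that arc, its slope is $2\|v\|_{\rm Lip}$-Lipschitz. Extend the slope to the plane, double the widths, and apply \eqref{lp}.

For one-variable fields and a fixed width, $L^p$ bounds for $p>1$ are due to Bateman \cite{B1}. For all widths, Bateman and Thiele \cite{BT} proved $|\{M_\delta\one_H>\sigma\}|\lesssim\delta^{-1}\sigma^{-2}|H|$ and asked whether the power of $\sigma$ can be lowered. A geometric mean of \eqref{weak} and \eqref{lp} shows that it can. Recently Long \cite{Lo} proved the $L^2$ bound for Zygmund's maximal operator over line segments (see also \cite{LZ}), and the $L^2$ bound for the Hilbert transform along Lipschitz fields was obtained in \cite{O}. We do not use these results.

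To see the sharpness, let $v(x,y)$ be the fractional part of $100x$ and let $N=c/\delta$. Then $\calr_\delta$ contains all rectangles of width $1$, length at most $N$, and slope in $[0,1]$. For $f(z)=(1+|z|)^{-1}\one_{|z|\le N}$ we have $\|f\|_2^2\sim\log N$, while $M_\delta f(z)\gtrsim|z|^{-1}\log|z|$ on a sector of $\{2\le|z|\le N/2\}$. This matches both \eqref{weak} and \eqref{strong}. The indicator of the unit disc shows that the exponent in \eqref{lp} is at least $\frac2p-1$. We do not determine the best exponent for $p<2$.

Our selection of rectangles, and the estimates at a fixed angle in Section \ref{l2proof}, come from \cite{LL1,BT}. The bounds \eqref{weak} and \eqref{strong} have the form of Katz's bounds for $\frac1\delta$ fixed directions \cite{K1,K2}. Measuring a set of directions by the branching of a tree goes back to \cite{B3}. The proof of \eqref{lp} is modeled on the theory of lacunary directions of finite order \cite{NSW,SS,A}, and it passes to martingales in the manner of \cite{CWW}.

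\section{Outline of proof}

We use the two grids $\{2^k([0,1)+j\pm(-1)^k/3):j,k\in\bbz\}$. At length $2^k$ their endpoints are at least $2^k/3$ apart. So every point is \emph{central} in an interval $I$ of length $2^k$ from one of the grids, meaning that its distance to the endpoints is at least $|I|/6$.

It is enough to consider finitely many rectangles, and after a dilation we may take $\Lambda=1$. We replace the rectangles by parallelograms
\[
R=\{(x,y):x\in I_R,\ |y-\ell_R(x)|\le w_R/2\},
\]
where $I_R$ is a grid interval of length $L_R$ and $\ell_R$ is affine with slope $s_R\in[-1,2]$. Write $e_R=w_R/L_R$, and let $R^\eps$ be $R$ shrunk about its center by the factor $1-\eps$.

Given $R_0\in\calr_\delta$ of length $L$ and width $w$, let $\ell_R$ be its axis and $w_R=100w$. Choose $I_R$ with $6L<L_R\le12L$ so that the center of $R_0$ projects to a central point. Then $R_0\subseteq R^{1/20}$, $|R|\sim|R_0|$, and $L_R\le\frac14$. After replacing $\delta$ by $\delta/24$, we get from \eqref{lip} that
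\begin{equation}\label{popular}
|\{x\in I_R:|v(x,\ell_R(x))-s_R|\le e_R\}|\ge\delta L_R.
\end{equation}
We treat the two grids separately, so all $I_R$ lie in one grid.

Let $M_2$ be the uncentered maximal operator in the vertical variable. Go through the parallelograms in order of decreasing length, and select $Q$ if it contains a point $z_Q$ with
\begin{equation}\label{select}
M_2\Big(\sum_{R\text{ selected before }Q}\one_R\Big)(z_Q)<10^{-3}.
\end{equation}
Let $\cals$ be the selected family, and put
\[
\nu=\sum_{R\in\cals}|R|,\qquad F=\sum_{R\in\cals}\one_R,\qquad F_\eps=\sum_{R\in\cals}\one_{R^\eps}.
\]
Since $M_2$ is of weak type $(1,1)$, the union of all the parallelograms has measure $O(\nu)$.

\begin{lemma}\label{cover}
We have
\begin{equation}\label{l2}
\int F^2\lesssim\nu\log\tfrac1\delta.
\end{equation}
For $2\le q<\infty$ and $0<\eps<1$ there is $C=C(q,\eps)$ such that
\begin{equation}\label{lq}
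\int F_\eps^q\le C\delta^{-C}\nu.
\end{equation}
\end{lemma}

If $|f|$ has average greater than $\lambda$ on each original rectangle, then $\lambda\nu\lesssim\int|f|F_{1/20}$. H\"older's inequality now gives \eqref{weak} and the weak form of \eqref{lp}, and interpolation gives \eqref{lp}. For \eqref{strong} we argue as in \cite{St}. Cutting $f$ at heights $\lambda/3$ and $T\lambda$ gives
\[
|\{M_\delta f>\lambda\}|\lesssim\frac{\log\frac1\delta}{\lambda^2}\int_{\lambda/3<|f|\le T\lambda}|f|^2+\frac{\delta^{-C}}{\lambda^{3/2}}\int_{|f|>T\lambda}|f|^{3/2}.
\]
Integrate against $\lambda\,d\lambda$ and take $T=\delta^{-2C}$. (In the setting of \cite{B2}, the theorem of \cite{B1} can replace \eqref{lp} in this step.)

\subsection{Agenda}
It remains to prove Lemma \ref{cover}. Section \ref{ingredients} states three lemmas and deduces \eqref{l2} from the first, which is proved in Section \ref{markproof}. Section \ref{lqproof} proves \eqref{lq}. The other two lemmas are proved in Section \ref{rest}.

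\subsection{Notation}
Points are written $z=(x,y)$, and $R_x$ is the vertical section of $R$ over $x$. All parallelograms from now on belong to $\cals$. We regard $R$ as a union of \emph{segments} of slope $s_R$; sliding a subset of $R_x$ along them preserves its measure. For an interval $B$, $CB$ is the concentric dilate. We write $X\lesssim Y$ for $X\le CY$.

\section{The main ingredients}\label{ingredients}

\subsection{Statements}

The first lemma says that over a typical $x$, the slopes behave like a lacunary set of order $O(\log\frac1\delta)$. It is the only place where the vector field is used.

\begin{defn}
We call $R$ and $Q$ \emph{rivals} at $x$ if $x\in I_R\cap I_Q$,
\[
|s_R-s_Q|\ge64\max(e_R,e_Q),\qquad|\ell_R(x)-\ell_Q(x)|\le\tfrac13|s_R-s_Q|.
\]
\end{defn}

\begin{lemma}\label{marks}
Let $\kappa\ge2$. To each $R$ and $x\in I_R$ one can measurably assign a finite set of powers of two, the \emph{marks} of $R$ at $x$, with the following properties.
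\begin{enumerate}
\item If $R,Q$ are rivals at $x$, and $\alpha$ is the power of two with $\alpha\le|s_R-s_Q|<2\alpha$, then $\alpha$ is a mark of $R$ or of $Q$ at $x$.
\item The number $N(R,x)$ of marks satisfies $\sum_R\int_R\kappa^{N(R,x)}\,dz\le C\delta^{-C}\nu$, with $C=C(\kappa)$.
\end{enumerate}
\end{lemma}

The second lemma will be used on vertical lines. Let $\gamma(g,K)$ be the supremum of $|K|^{-1}|\int_Kg\Phi|$ over all $\Phi$ with $\int_K\Phi=0$ and Lipschitz constant at most $1/|K|$.

\begin{lemma}\label{vertical}
For each grid interval $K\subseteq K_0$, let $g_K\ge0$ be a bounded function on $K$. Suppose $g_{K'}\le g_K$ on $K'$ whenever $K'\subset K$. Then for $t>0$,
\[
\sum_{K:\ \int_Kg_K\le t|K|}|K|\,\gamma(g_K,K)^2\lesssim t\int_{K_0}g_{K_0}.
\]
\end{lemma}

The third lemma will be used on slanted lines. Let $b=2^{12}$. Fix a grid and a power of two $\rho$, and let $J_t(x)$ be the grid interval of length $\rho b^{-t}$ containing $x$. For each such interval $J$, let $Y_J$ be a $C^1$ function on $J$ with mean zero, only finitely many of them nonzero. Their values lie in a vector space with Hilbertian seminorms $\|\cdot\|_1\le\dots\le\|\cdot\|_{j_*}$. Put $a_{J,j}=|J|\sup_J\|Y_J'\|_j$. At a given $x$, write $Y_t$ and $a_{t,j}$ for the quantities with $J=J_t(x)$.

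Given $n\ge2$ and $\Gamma_1\ge1$, a \emph{chain} at $x$ consists of
\begin{itemize}
\item intervals of integers $T_i=[t_i',t_i'')$, $1\le i\le p$, possibly empty, with $t_i''\le t_{i+1}'\le t_i''+4$;
\item indices $j_1\ge\dots\ge j_p$;
\item powers of two $\lambda_1<\dots<\lambda_p\le n^{\Gamma_1}\lambda_1$ such that $\sum_{t\in T_i}a_{t,j_i}^2\le\lambda_i^2$.
\end{itemize}
Its \emph{oscillation} is $\sum_i\lambda_i^{-1}\max_T\|\sum_{t\in T}Y_t(x)\|_{j_i}$, where $T$ runs over subintervals of $T_i$.

\begin{lemma}\label{chain}
Suppose $j_*\le\log n$. There are $C=C(\Gamma_1)$ and a function $E\ge0$ with
\[
\int E^2\le Cn^{-2\Gamma_1}\sum_J|J|\,a_{J,j_*}^2,
\]
such that every chain at $x$ with $\lambda_1>E(x)$ has oscillation at most $C\log n$.
\end{lemma}

\subsection{Proof of estimate \eqref{l2}}\label{l2proof}

Apply Lemma \ref{marks} with $\kappa=2$. By Jensen's inequality, $\sum_R\int_RN(R,x)\lesssim\nu\log\frac1\delta$. We must sum $|R\cap Q|$ over intersecting pairs with $R$ selected before $Q$. For these, $I_Q\subseteq I_R$. Write $\sigma=|s_R-s_Q|$.

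A segment of $R$ that meets $Q$ passes within $w_Q+\sigma L_Q$ of $z_Q$, and it stays in $Q$ for a horizontal length at most $\min(L_Q,w_Q/\sigma)$. So for fixed $Q$, \eqref{select} shows that the pairs with $\sigma\le64e_Q$ contribute $O(|Q|)$. The same holds for the pairs with $\alpha\le\sigma<2\alpha$, for each $\alpha\ge e_Q$.

The case $64e_Q<\sigma<64e_R$ does not occur. It would put $Q$ within vertical distance $128w_R$ of $R$, contrary to \eqref{select}. Hence the pairs with $\sigma>64e_Q$ are rivals at every point of $I_Q$.

Fix a power of two $\alpha$, and consider these pairs with $\alpha\le\sigma<2\alpha$. If $\alpha$ is a mark of $Q$ on at least half of $I_Q$, the pairs involving $Q$ contribute at most $Cw_Q|\{x:\alpha\text{ is a mark of }Q\}|$. In every remaining pair, $\alpha$ is a mark of $R$ on at least half of $I_Q$. Fix $R$ and a segment $\ell$ of $R$. Let $\mathcal Q$ be the family of remaining partners of $R$ that meet $\ell$, and let $U$ be the union of their intervals. Then $|U|\le2|\{x:\alpha\text{ is a mark of }R\}|$. We claim that
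\begin{equation}\label{packing}
\int\sum_{Q\in\mathcal Q}\one_Q(x,\ell(x))\,dx\lesssim|U|.
\end{equation}

Partition $U$ into the maximal grid intervals $J\subseteq U$ that strictly contain no $I_Q$, $Q\in\mathcal Q$. If $J$ is one of the $I_Q$, let $Q^*$ be the last selected member of $\mathcal Q$ with this interval. Otherwise the parent of $J$ strictly contains some $I_{Q^*}$. In both cases, every other $Q\in\mathcal Q$ whose interval meets $J$ was selected before $Q^*$ and has $I_Q\supseteq I_{Q^*}$. The segments of these $Q$ that cross $\ell$ over $J$ pass within $C\alpha|J|$ of $z_{Q^*}$. By \eqref{select} their total width is $O(\alpha|J|)$. So the integral over $J$ is $O(|J|)$, which proves \eqref{packing}.

Integrating over $\ell$ and summing over $R$ and $\alpha$ gives $\int F^2\lesssim\nu+\sum_R\int_RN(R,x)$, and \eqref{l2} follows.

\section{Proof of the marking Lemma \ref{marks}}\label{markproof}

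We start with an elementary inequality. Put $\mu=1/(4\kappa)$ and $\kappa'=2\cdot8^{1/\mu}$. For a finitely supported nonnegative sequence $r=(r_j)_{j\ge0}$, let
\[
S_j=r_0+\dots+r_j,\qquad\Phi(r)=\Big(\sum_{j\ge0}24^{-j}S_j^\mu\Big)^{1/\mu}.
\]
The function $\Phi$ increases with the $S_j$, and it is superadditive because $\mu<1$.

\begin{claim}\label{mix}
If $\Phi(r^0)\ge\Phi(r^1)$ and $r=r^0+r^1+\kappa'\min(r^0,r^1)$, then $\Phi(r)\ge\Phi(r^0)+\kappa\Phi(r^1)$.
\end{claim}

\begin{proof}
We may assume $\Phi(r^0)=1$ and $\Phi(r^1)=\tau\in(0,1]$. Then $p_j=24^{-j}(S^0_j)^\mu$ and $q_j=24^{-j}(S^1_j/\tau)^\mu$ are probability vectors. Discard $j$ if $q_j<p_j/4$, or if $r^1_j<S^1_j/2$, or if both $q_j<2p_j$ and $r^0_j<S^0_j/2$. In the second case $q_j\le q_{j-1}/12$, and in the third $p_j\le p_{j-1}/12$. So the discarded $q$-mass is at most $\frac14+\frac1{12}+\frac16=\frac12$.

For the other $j$ we show that $24^{-j}S_j^\mu-p_j\ge\tau q_j/2$. By concavity in $\tau$, we have $(1+2^{1/\mu}\tau)^\mu\ge1+\tau$. If $q_j\ge2p_j$, use $S_j\ge S^0_j+S^1_j$, note that $(p^{1/\mu}+\tau q_j^{1/\mu})^\mu-p$ decreases in $p$, and evaluate at $p=q_j/2$. If $q_j<2p_j$, then $\min(r^0_j,r^1_j)\ge\frac12\tau4^{-1/\mu}S^0_j$. Hence $S_j\ge(1+2^{1/\mu}\tau)S^0_j$, and the difference is at least $\tau p_j$.

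Summing, $\Phi(r)^\mu\ge1+\tau/4\ge(1+\kappa\tau)^\mu$.
\end{proof}

Now consider a finite forest. Each node $\omega$ carries a set $X_\omega\subset\bbr$ containing the sets of its children. Each node has at most one distinguished pair of children $\omega_0,\omega_1$, and for this pair $X_{\omega_0}\cap X_{\omega_1}=\emptyset$. Write $u_\omega(J)=|X_\omega\cap J|/|J|$. Suppose each $R$ sits at a node $\omega$ with $u_\omega(I_R)\ge\delta$. Starting from the leaves, define
\[
Z_\omega=\sum_{R\text{ at }\omega}w_R\one_{I_R}+\sum_{\omega'\text{ child of }\omega}Z_{\omega'}+(\kappa-1)\min(Z_{\omega_0},Z_{\omega_1}),
\]
omitting the last term if there is no distinguished pair.

\begin{claim}\label{tree}
$\sum_{\omega\text{ root}}\int Z_\omega\le C\delta^{-C}\nu$, with $C=C(\kappa)$.
\end{claim}

\begin{proof}
Let $\beta=8\kappa'^2$. Say that $J$ has \emph{level} $j$ at $\omega$ if $2^{-j-1}<u_\omega(J)^\beta\le2^{-j}$. We give each node a finite list of grid intervals $J$ with weights $c_J>0$. Let $r^\omega_j=\sum c_J\one_J$, summed over the listed intervals of level $j$, and call $\sum c_J|J|u_\omega(J)^{-\beta}$ the \emph{cost} of the list.

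The list of $\omega$ has three parts. The first is the union of the lists of its children. The second consists of the $I_R$ for $R$ at $\omega$, with weight $24^{j/\mu}w_R\le\delta^{-C}w_R$, where $j$ is the level of $I_R$. The third consists, for each $j$, of extra intervals of level at most $j$ whose weighted sum dominates $\kappa'\min(r^{\omega_0}_j,r^{\omega_1}_j)$. Levels can only decrease from child to parent. So Claim \ref{mix} and induction give $Z_\omega\le\Phi(r^\omega)$ pointwise. Also $\int\Phi(r^\omega)$ is at most $C$ times the cost. It therefore suffices to choose the extra intervals so that the first and third parts together cost no more at $\omega$ than the lists of the children did.

Fix $j$, and combine repeated intervals within each list. For $i=0,1$ and $t>0$, let $\mathcal J_i(t)$ consist of the level $j$ intervals $J$ in the list of $\omega_i$ with
\[
\sum_{J'\supsetneq J}c_{J'}\le t<\sum_{J'\supseteq J}c_{J'},
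\]
the sums being over level $j$ intervals of that list. These intervals partition $\{r^{\omega_i}_j>t\}$, and each $J$ occurs for a set of $t$ of measure $c_J$. So we may treat a single $t$, with all weights equal to $1$, and then integrate in $t$.

Let $J$ be maximal in $\mathcal J_0(t)\cup\mathcal J_1(t)$, say $J\in\mathcal J_0(t)$, and let $u=u_{\omega_0}(J)$. Suppose the intervals of $\mathcal J_1(t)$ cover a proportion $\vartheta$ of $J$. Since $X_{\omega_0}$ and $X_{\omega_1}$ are disjoint, $u_\omega(J)\ge u(1+\vartheta/2)$. Thus the cost of $J$ is divided by at least $1+\beta\vartheta/2$. If $\vartheta\ge1/(4\kappa')$, add $J$ with weight $\kappa'$. Otherwise add, with weight $\kappa'$, the intervals of $\mathcal J_1(t)$ inside $J$. Relative to the old cost $|J|u^{-\beta}$, the new cost of $J$ and the added intervals is at most
\[
\frac{1+\kappa'}{1+\beta\vartheta/2}\qquad\text{or}\qquad\frac1{1+\beta\vartheta/2}+2\kappa'\vartheta,
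\]
respectively. By the choice of $\beta$, this is at most $1$ in each case.
\end{proof}

\begin{proof}[Proof of Lemma \ref{marks}]
We work separately over each grid interval $I_0$ of length $\frac14$. Identify a line with the point of $\bbr^2$ given by its value at the left endpoint of $I_0$ and its slope. Choose one of the four products of our two grids, and a residue modulo $8$. The squares of side $2^k\le2^{20}$, with $k$ in this residue class, form a forest. For a square $\omega$ of side $\sigma$, let
\[
X_\omega=\{x\in I_0:|v(x,\ell(x))-\ell'|\le\sigma\text{ for some }\ell\in\overline\omega\}.
\]
Let $R$ sit at the smallest square of side at least $e_R$ containing $\ell_R$. By \eqref{popular}, $u_\omega(I_R)\ge\delta$ there. We keep only these squares and their ancestors.

Call two sibling squares of side $\sigma$ \emph{opposed} if they contain lines $\ell_0,\ell_1$ with $|\ell_0'-\ell_1'|\ge32\sigma$ and $\sup_{I_0}|\ell_0-\ell_1|\le\frac23|\ell_0'-\ell_1'|$. Opposed squares have disjoint sets $X$. Indeed, at a common point, \eqref{lip} would give $|\ell_0'-\ell_1'|\le7\sigma+\frac23|\ell_0'-\ell_1'|$.

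Now also choose a pair of positions of children within a parent, and distinguish the children in these positions whenever they are opposed. Altogether we have made one of $T=O(1)$ choices. For each choice, apply Claim \ref{tree} with $\kappa^T$ in place of $\kappa$. For each distinguished pair, of side $\sigma$, and each $x$, pick the child with the smaller $Z(x)$, breaking ties in a fixed way. Give the mark $32\sigma$ at $x$ to every $R$ sitting at or below that child.

The sum of the functions $Z$ over the roots is then $\sum_Rw_R\one_{I_R}\kappa^{TN'(R,x)}$, where $N'$ counts the marks coming from this choice. Since $N\le T\max N'$, property 2 follows.

Finally, let $R,Q$ be rivals with $\alpha\le|s_R-s_Q|<2\alpha$. Then $\sup_{I_0}|\ell_R-\ell_Q|\le(\frac13+\frac14)|s_R-s_Q|$. For some choice, the two lines lie in a common square of side $8\alpha$, and in its distinguished children of side $\alpha/32\ge e_R,e_Q$. This gives property 1.
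\end{proof}

\section{Proof of estimate \eqref{lq}}\label{lqproof}

We estimate a vertical square function. At each frequency, the marks organize the slopes into a shallow tree, in which the children of a node form a lacunary family. Along a suitable line the contributions of these children are nearly martingale differences. So they add in $\ell^2$ except on a very small set, and we can use Lemma \ref{chain} to control the losses from all generations at once.

\subsection{Reduction to a square function}

By \eqref{l2}, estimate \eqref{lq} holds for $q=2$. Assume it holds for some exponent $r\ge2$ and all $\eps$. Fix $\eps<\frac13$. By rescaling a fixed smooth bump, choose $\phi_R(x,y)=\beta_R(x)\tilde\beta_R(y-\ell_R(x))$ with $\one_{R^{3\eps}}\le\phi_R\le\one_{R^{2\eps}}$. Let $G=\sum_R\phi_R$. We will prove that
\begin{equation}\label{tail}
|\{G>n\}|\lesssim n^{-6r/5}\big(\|F_\eps\|_r^r+\nu\big)\qquad\text{for }n\ge n_0,
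\end{equation}
where $n_0$ is polynomial in $\frac1\delta$. Since $\|G\|_1\le\nu$, this gives \eqref{lq} for $q\le11r/10$, with $3\eps$ in place of $\eps$. Iteration then gives all $q$.

Set
\[
\Gamma=4r+2,\qquad D=n^{1/4},\qquad d=\lfloor\eta\log n\rfloor,\qquad m=10d.
\]
Constants $C$ may now depend on $r$ and $\eps$, but not on $\eta$. We take $\eta=\eta(r,\eps)$ so small that each factor below of the form $C^m$ or $(C/\eta)^m$ is at most $n^{1/1000}$. After that we take $n_0$ large.

Apply Lemma \ref{marks} with $\kappa=e^{12(\Gamma+1)/\eta}$. We may assume that $\sum_R\int_R\kappa^N$ and $\int F^2$ are at most $n\nu$. A \emph{scale} is an integer power of $b$. For a scale $\alpha$, say that $R$ is \emph{$\alpha$-marked} at $x$ if it has a mark in $[b^{-4}\alpha,b\alpha]$. This happens for at most $6N(R,x)$ scales. For $\theta\in\alpha\bbz$, define
\[
F_{\alpha,\theta}=\sum_{|s_R-\theta|\le10\alpha}\one_R\one_{R\text{ is $\alpha$-marked at }x},\qquad\Omega_{\alpha,\theta}=\{M_2F_{\alpha,\theta}\ge1\}.
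\]
Then
\begin{equation}\label{omega}
\sum_{\alpha,\theta}|\Omega_{\alpha,\theta}|\lesssim\sum_{\alpha,\theta}\int F_{\alpha,\theta}\lesssim n\nu.
\end{equation}
Let $F_{\rm bad}=\sum_R\one_R\one_{6N(R,x)>d}$, which has integral at most $n^{-\Gamma}\nu$. The set
\[
Z=\{M_2F_{\rm bad}\ge1\}\cup\{M_2F>n^\Gamma\}\cup\Big\{\sum_{\alpha,\theta}\one_{\Omega_{\alpha,\theta}}>n^\Gamma\Big\}
\]
has measure $O(n^{1-\Gamma}\nu)$.

Fix a real even $\psi_0\in C_c^\infty(-1,1)$ with mean zero and $\widehat{\psi_0}\ge1$ on $\frac12\le|\xi|\le2$. Let $\psi$ be the convolution of $m$ copies of $\psi_0$. For negative $a$, let $\psi^{(a)}$ be the compactly supported antiderivative of order $|a|$. For $|a|<m$, the function $\psi^{(a)}$ is supported in $[-m,m]$, has mean zero, and has $C^1$ norm at most $C^m$. Put $\psi_\rho=\rho^{-1}\psi(\cdot/\rho)$ and $SG=(\sum_{\rho\in2^\bbz}|\psi_\rho*G|^2)^{1/2}$, with convolution in $y$.

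\begin{claim}\label{square}
Outside $Z$ we have $SG\le n^{1/100}(G_1+G_2)+G_3$, where
\[
\|G_1^2\|_r\le C^mD^2\|F_\eps\|_r,\qquad\|G_2\|_r\le C^mD^{-1}\|F_\eps\|_r,\qquad\|G_3\|_2^2\le n^{-\Gamma}\nu.
\]
\end{claim}

This implies \eqref{tail}. Divide a standard Littlewood--Paley cutoff by $\widehat\psi$ to get a dual square function $\tilde S$, whose norm on $L^p$, $1<p<\infty$, is $O_p(m)$. For $H=\{G>n\}$ we have $n|H|\le\int SG\cdot\tilde S\one_H$. Since $\|SG\|_2\le C^m(n\nu)^{1/2}$, H\"older's inequality gives
\begin{align*}
n^{49/50}|H|\lesssim{}&D\|F_\eps\|_r^{1/2}|H|^{1-\frac1{2r}}+D^{-1}\|F_\eps\|_r|H|^{1-\frac1r}\\
&+(n^{-\Gamma}\nu|H|)^{1/2}+(n\nu)^{1/2}|Z|^{1/4}|H|^{1/4}.
\end{align*}
Whichever term is largest, \eqref{tail} follows. The rest of this section proves Claim \ref{square}.

\subsection{Amplitudes and heavy sectors}

Fix $\rho$ and let $h=2^m\rho$. Call $R$ \emph{thin} if $w_R\le Dh$. For the other $R$ we have $|\psi_\rho*\phi_R|\le C^m(\rho/w_R)\one_{R^\eps}$. Their total contribution to $SG$ is at most $C^mF_\eps/D$, which we put into $G_2$.

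For a function $\varphi$ of the slope, define a function of $u\in\bbr$ by
\[
P_z[\varphi](u)=\sum_{R\text{ thin}}\varphi(s_R)\,(\psi_\rho*\phi_R)(x,y+\rho u).
\]
We measure such functions by the seminorms
\[
\|f\|_j^2=\sum_{|a|\le3j}\int_{|u|\le bj}|f^{(a)}|^2,\qquad1\le j\le2d+3.
\]
Say that $\varphi$ is \emph{adapted} to $(A,\alpha)$ if it is supported in $A$, bounded by $1$, and has Lipschitz constant at most $1/\alpha$. Define
\[
\cala_j(z,A,\alpha)=\sup_{\varphi\text{ adapted}}\|P_z[\varphi]\|_j,\qquad
\Delta(z,A,\alpha)=\sum_{\substack{R\text{ thin},\ s_R\in A\\ \alpha L_R\ge Dh}}\frac{|R^\eps_x\cap[y-\frac h6,y+\frac h6]|}{\alpha L_R}.
\]
Suppose $y$ is central in a grid interval $K$ of length $h$, and $\varphi$ is adapted to $(A,\alpha)$, where $A$ is an interval of length comparable to $\alpha$. Writing $\varphi(s)=\int_A\varphi'(s')\one_{s\ge s'}\,ds'$ for $s\in A$, we get, for any function $\chi$,
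\begin{equation}\label{togamma}
\|P_z[\varphi\chi]\|_j^2\le\frac{C^m}{|A|}\int_A\gamma\Big(\sum_{R\text{ thin},\ s_R\in A,\ s_R\ge s'}\chi(s_R)\phi_R(x,\cdot),\,K\Big)^2ds'.
\end{equation}

Fix one of the two grids in the vertical variable, and let $K$ denote its interval of length $h$ containing $y$. A \emph{sector} is an interval $B=[\theta-\alpha,\theta+\alpha]$ whose radius $\alpha$ is a scale. It is \emph{heavy} at $z$ if there is a grid interval $K'\supseteq K$ with
\[
\sum_{s_R\in5B,\ w_R\le D|K'|}\int_{K'}\phi_R(x,\cdot)>D^2|K'|.
\]
We call the $R$ that contribute to this sum the \emph{witnesses}.

\begin{claim}\label{long}
Let $B$ be heavy at $z$ as above, and let $C_0$ be a constant. Let $|x'-x|\le C_0h/\alpha$ and $y'=y+\theta(x'-x)$. For large $n$, the following hold.
\begin{enumerate}
\item Each witness has $L_R\ge D^{3/2}|K'|/\alpha$. Hence $x'\in I_R$, and $e_R$, $w_R$, $|K'|$ are at most $\alpha/\sqrt D$. Over $x'$, the witnesses have total width at least $D^2|K'|$ within $C|K'|$ of $y'$.
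\item If $R$ is thin, $|s_R-\theta|\le C_0\alpha$, and $R_{x'}$ comes within $C_0h$ of $y'$, then $L_R\ge D^{3/2}h/\alpha$ and $e_R\le\alpha/\sqrt D$.
\end{enumerate}
\end{claim}

\begin{proof}
Suppose the members of a family have widths at most $w$, have slopes in an interval of length $\sigma$, and all meet $\{x\}\times K'$. Slide their sections to the vertical line through $z_Q$, where $Q$ is the last selected member. Then \eqref{select} gives
\[
\sum|R_x\cap K'|\lesssim|K'|+w+\sigma\min L_R.
\]
Applying this to the witnesses gives the length bound in part 1. The rest of part 1 follows because $L_R\le1$ and $x$ is at distance at least $\eps L_R$ from the ends of $I_R$. For part 2, apply the same inequality over $x'$ to the witnesses together with $R$, using an interval of length $C|K'|$.
\end{proof}

\begin{claim}\label{count}
Let $z\notin Z$. Consider sectors with centers $\theta_a$ and radii $\alpha_a$ such that $|\theta_a-\theta_{a'}|>100\max(\alpha_a,\alpha_{a'})$ for $a\ne a'$. Suppose each is heavy at a point $z_a$ with $|x-x_a|\le h/\alpha_a$ and $|y-y_a-\theta_a(x-x_a)|\le h$. Then there are $O(n^\Gamma)$ of them.
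\end{claim}

\begin{proof}
Given $a$, let $\theta_{a'}$ be the nearest other center. Let $\alpha$ be the scale with $\alpha/b<|\theta_a-\theta_{a'}|\le\alpha$, and let $\theta\in\alpha\bbz$ be nearest to $\theta_a$. By Claim \ref{long}, every witness for $a$ is a rival at $x$ of every witness for $a'$. So one of the two sets of witnesses is entirely $\alpha$-marked, and $z\in\Omega_{\alpha,\theta}$. The map $a\mapsto(\alpha,\theta)$ is $O(1)$-to-one.
\end{proof}

\subsection{Defining the tree of sectors}

Fix $x$. Let $W_\alpha$ be the grid interval of length $b^{-4}\alpha$ containing $y$. Say that $R$ is \emph{visible} at scale $\alpha$ if $R_x$ meets $W_\alpha$ and $e_R\le b^{-4}\alpha$. If the slopes of two visible parallelograms differ by an amount in $[b^{-3}\alpha,b\alpha]$, they are rivals, so one of them is $\alpha$-marked.

The root, of generation $0$, is $[-b,b]$. Let $B=B_0$ be a node with center $\theta_0$ and radius $\alpha_0$, and put $\alpha_i=b^{-i}\alpha_0$. Let $\mathcal U_i$ consist of those $R$ with slope in $3B$ that are visible at scale $\alpha_i$ and are not $\alpha_{i'}$-marked for any $0\le i'\le i$. These families decrease. By induction, the slopes in $\mathcal U_i$ differ by less than $b^{-3}\alpha_i$.

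If no member of $\mathcal U_0$ has slope in $2B$, put $\theta_i=\theta_0$ for all $i$. Otherwise let $\theta_{i+1}$ be the slope of the first selected member of $\mathcal U_i$, or $\theta_i$ if $\mathcal U_i$ is empty. Let $B_i$ have center $\theta_i$ and radius $\alpha_i$. Then $5B_{i+1}\subset3B_i$, and $|\theta_{i+1}-\theta_i|\le b^{-2}\alpha_i$ for $i\ge1$. Put
\[
A_0=\tfrac32B_0\setminus2B_1,\qquad A_i=5B_i\setminus2B_{i+1}\quad(i\ge1).
\]
The \emph{children of $B$ at step $i$} are the sectors of radius $\alpha_{i+2}$ centered at the points of $A_i\cap\alpha_{i+2}\bbz$. They have three properties.
\begin{itemize}
\item[(a)] For the children $B'$, the sets $100B'$ lie in $3B$ and have bounded overlap. The same is true of the $A_i$. So over generations $0,\dots,d+1$, these sets overlap at most $C^d$ times.
\item[(b)] Let $B'$ be a child at step $i$. If $R$ is visible at scale $\alpha_i$ and $s_R\in100B'$, then $R\notin\mathcal U_i$. So $R$ is $\alpha_{i'}$-marked for some $0\le i'\le i$.
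\item[(c)] Any function adapted to $(\frac92B_i\setminus\frac52B_{i+1},\alpha_i)$ with $i\ge1$, or to $(B_0\setminus\frac52B_1,\alpha_0)$ with $i=0$, is a sum of $O(1)$ functions adapted to children at step $i$. This follows from a partition of unity.
\end{itemize}

We now prune the tree. At a node $B$, let $i(B)$ be the first $i$ for which $B_i$ is not heavy at $z$, and keep only the children at steps $i<i(B)$. If a sector of radius $\alpha$ is heavy, then $K\subseteq K'\subseteq W_\alpha$ by Claim \ref{long}. So the pruned tree is finite and depends only on $x$ and $K$.

If $z\notin Z$, each heavy node has a witness with $6N(R,x)\le d$. This witness is visible at the scale of the node. By (a) and (b), it is marked at a new scale for each generation above the node. Hence heavy nodes have generation at most $d$, and the pruned tree ends by generation $d+1$. For $z\in Z$ we simply cut it off there.

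Fix a Lipschitz $\chi$ with $\one_{[-3,3]}\le\chi\le\one_{[-4,4]}$, and write $\chi_{\theta,\alpha}(s)=\chi((s-\theta)/\alpha)$. At a node $B$ of generation $j$, put $\chi_0=1$ and $\chi_i=\chi_{\theta_i,\alpha_i}$ for $i\ge1$. Define
\begin{gather*}
\cala(B)=\cala_{2j+1}(z,B,\alpha_0),\qquad
\cala^0(B)=\sup_{\varphi\text{ adapted to }(B,\alpha_0)}\|P_z[\varphi\chi_{i(B)}]\|_{2j+1},\\
\Delta(B)=C^m\sum_{1\le i<i(B)}\Delta(z,A_i,\alpha_i).
\end{gather*}
Here $C^m$ is the factor appearing in Claim \ref{tile} below. Let $G_1^2$ be the sum of $\cala^0(B)^2$ over the nodes of the pruned tree, over both vertical grids, and over all $\rho$ for which $y$ is central in $K$. Add the corresponding sum of the $\Delta(B)$ to $G_2$.

\begin{claim}\label{ends}
The functions $G_1$ and $G_2$ satisfy the bounds in Claim \ref{square}.
\end{claim}

\begin{proof}
Fix $x$ and a grid interval $K_0$. A node $B$ of the unpruned tree is determined by the interval $W=W_\alpha$ used at the step that created it, and it occurs for every $y\in W$. For the root take $W=\bbr$.

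As $K\subseteq W$ shrinks, $i(B)$ increases, so $\chi_{i(B)}$ decreases. The family of thin parallelograms also decreases. Since $B_{i(B)}$ is not heavy, the functions in \eqref{togamma}, with $A=B$ and $\chi=\chi_{i(B)}$, have average at most $D^2$ on $K$. So Lemma \ref{vertical} gives
\[
\sum_{K\subseteq K_0\cap W}|K|\sup_{y\text{ central}}\cala^0(B)^2\le C^mD^2\int_{K_0\cap W}\sum_{s_R\in B}\phi_R(x,\cdot).
\]
By (a), the sum of this over all nodes is at most $C^mD^2\int_{K_0}F_\eps(x,\cdot)$.

For $\Delta$, note that $\sum h/(\alpha L_R)\le2/D$, where the sum is over dyadic $h\le\alpha L_R/D$. By (a) again, the sum of $|K|\sup_y\Delta(B)$ over $K\subseteq K_0$ and all nodes is at most $C^mD^{-1}\int_{K_0}F_\eps(x,\cdot)$.

Finally, if $c_K\ge0$ and $\sum_{K\subseteq K_0}|K|c_K\le\int_{K_0}f$ for all $K_0$, then $\|\sum c_K\one_K\|_r\lesssim\|f\|_r$. This follows by duality from the dyadic maximal theorem. Integrating in $x$ finishes the proof.
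\end{proof}

\subsection{Martingales along lines}

Keep $\rho$ and the vertical grid fixed. A \emph{seed} is a pair $(z,B)$, where $z\notin Z$ and $B$ is a sector, with center $\theta$ and radius $\alpha\le b$, that is heavy at $z$. Its \emph{line} passes through $z$ with slope $\theta$. Its \emph{cell} is the standard dyadic interval of length $\rho/\alpha$ containing $x$. A seed $(z_*,B_*)$ with line $\ell$ \emph{serves} $(z,B)$ if $x$ lies in the cell of $(z_*,B_*)$ and
\[
\alpha_*\le\alpha,\qquad|\theta-\theta_*|\le100\alpha,\qquad|y-\ell(x)|\le300\rho.
\]
In order of increasing radius, choose seeds that are not served by those already chosen. The radii are bounded below and the seeds lie in a bounded set. So after finitely many choices every seed is served. We identify the chosen seeds with their lines.

Let $\ell$ be a chosen line, of slope $\theta$. For a scale $\alpha$, let $\zeta_\alpha=\chi_{\theta,\alpha}-\chi_{\theta,\alpha/b}$. It is supported in $A_\alpha^\ell=\{s:3\alpha/b\le|s-\theta|\le4\alpha\}$. Define
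\[
X_\alpha(x)=P_{(x,\ell(x))}[\zeta_\alpha],\qquad U_\alpha(x)=\Big(P_{(x,\ell(x))}\Big[\frac{\rho\,\zeta_\alpha(s)}{\theta-s}\Big]\Big)^{(-1)},
\]
where the antiderivative is taken in $u$. Take a smooth partition of unity $\{\xi_J\}$, indexed by the intervals of length $\rho/\alpha$ in both grids, with $\xi_J$ compactly supported inside $J$ and $|\xi_J^{(i)}|\lesssim|J|^{-i}$ for $i\le2$.

Say that $\ell$ \emph{uses} $J$ if it serves a seed $(z,B)$ with $x\in J$ and radius at most $b^{-2}\alpha$. In that case put $Y_J=\frac d{dx}(\xi_JU_\alpha)$; otherwise put $Y_J=0$. Each $Y_J$ has mean zero. We write $a_{J,j}$ as in Lemma \ref{chain}, with $j_*=2d+2$.

\begin{claim}\label{tile}
Suppose $\ell$ uses $J$, $x_0\in J$, $|y_0-\ell(x_0)|\le300\rho$, and $j\le j_*$. Then
\begin{gather*}
a_{J,j}\le C\cala_{j+1}(z_0,A^\ell_\alpha,\alpha)+C^m\Delta(z_0,A^\ell_\alpha,\alpha),\\
\|U_\alpha'(x_0)-X_\alpha(x_0)\|_j\le C^m\Delta(z_0,A^\ell_\alpha,\alpha).
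\end{gather*}
\end{claim}

\begin{proof}
We estimate $|J|^{i-1}\|\frac{d^i}{dx^i}U_\alpha(x)\|_j$ for $i=0,1,2$ and $x\in J$. The sector with center $\theta$ and radius $\alpha$ is heavy at the point of the served seed. By Claim \ref{long}, every $R$ that enters these estimates has $L_R\ge D^{3/2}h/\alpha$.

Differentiating $\beta_R$, or replacing $\beta_R(x)$ by $\beta_R(x_0)$, produces an error with a factor $O(|J|/L_R)$. The part of $R$ seen by the seminorm, when slid to $x_0$, lies in $R^\eps$ and within $h/6$ of $y_0$. So these errors total at most $C^m\Delta$. The difference $U_\alpha'-X_\alpha$ consists only of such terms, which proves the second estimate.

What remains is
\[
\sum_{R\text{ thin}}\zeta_\alpha(s_R)\Big(\frac{\theta-s_R}\alpha\Big)^{i-1}f_R^{(i-1)}\big(u+t(s_R)\big),
\]
where $f_R(u)=(\psi_\rho*\phi_R)(x_0,y_0+\rho u)$ and $\rho\,t(s)=\ell(x_0)-y_0+(\theta-s)(x-x_0)$. On $A^\ell_\alpha$ we have $|t(s)|\le304$ and $|t'(s)|\le1/\alpha$. By Taylor's formula,
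\[
f(u+t)=f(u-304)+(t+304)f'(u-304)+\int_{-304}^{304}(t-t')_+f''(u+t')\,dt'.
\]
With $t=t(s)$, each coefficient multiplied by $\zeta_\alpha(s)((\theta-s)/\alpha)^{i-1}$ is a bounded multiple of a function adapted to $(A^\ell_\alpha,\alpha)$. We have translated by less than $b$ and changed the order of differentiation by at most $3$. So the seminorm is at most $C\cala_{j+1}$.
\end{proof}

The next estimate is crude, but Lemma \ref{chain} gains an arbitrary power of $n$.

\begin{claim}\label{crude}
$\sum_\rho\sum_\ell\sum_J\rho|J|\,a_{J,j_*}^2\le C^mn^{3\Gamma+1}\nu$.
\end{claim}

\begin{proof}
Suppose $\ell$ uses $J$, with $|J|=\rho/\alpha$, because of a seed $(z,B)$. Let $\theta'\in\alpha\bbz$ be nearest to the slope of $\ell$. We average the square of the first estimate of Claim \ref{tile} over the points $z_0$ with $x_0\in J$ and $|y_0-\ell(x_0)|\le\rho$.

First we show that a given $(z_0,J,\theta')$ arises from only $O(n^\Gamma)$ lines. Fix one such line, with its point $z\notin Z$. All the others pass within $C\rho$ of $z$. Each of their cells contains one of the at most two standard dyadic intervals of length $|J|$ that meet $J$. So the lines fall into $O(1)$ classes, in each of which the cells are nested and the heights over $x$ differ by at most $\rho$. If two seeds in a class had $|\theta_a-\theta_{a'}|\le100\max(\alpha_a,\alpha_{a'})$, the earlier would serve the later. Hence Claim \ref{count} applies to each class.

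Next, let $K$ be an interval of length $h$, from either grid, in which $y_0$ is central. Consider the thin $R$ with $|s_R-\theta'|\le10\alpha$ for which $R^\eps_{x_0}$ meets $K$. By Claim \ref{long} they extend over $x$, and sliding moves $R^\eps_{x_0}\cap K$ to within $Ch$ of $y$. Since $M_2F(z)\le n^\Gamma$,
\begin{equation}\label{mass}
\sum|R^\eps_{x_0}\cap K|\le Cn^\Gamma|K|.
\end{equation}
Those with slope in $A^\ell_\alpha$ are rivals at $x_0$ of all the witnesses for $B$. So there are two cases. Either they are all $\alpha$-marked at $x_0$, or all the witnesses are, and then $\{x_0\}\times K\subset\Omega_{\alpha,\theta'}$.

Fix $x_0$, $\alpha$, $\theta'$, the grid of $K$, and the case, and let $\rho$ vary. Let $K_0$ be maximal among the intervals $K$ that occur. Use \eqref{togamma} with $A=[\theta'-10\alpha,\theta'+10\alpha]$ and $\chi=1$, keeping only the $\alpha$-marked $R$ in the first case. By \eqref{mass} and Lemma \ref{vertical}, the sum of $|K|\sup\cala_{j_*+1}^2$ over the occurring $K\subseteq K_0$ is at most
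\[
C^mn^\Gamma\int_{K_0}F_{\alpha,\theta'}(x_0,\cdot)\qquad\text{or}\qquad C^mn^{2\Gamma}|K_0|,
\]
in the respective cases. The same bounds hold for $\Delta^2$: we have $\Delta\lesssim n^\Gamma$ by \eqref{mass}, and the sum over $h$ is geometric. Now sum over $K_0$, integrate in $x_0$, and use \eqref{omega}.
\end{proof}

Apply Lemma \ref{chain} with $\Gamma_1=10\Gamma$ to each chosen line and each horizontal grid. Let $E_\rho(z)$ be the largest of the resulting values $E(x)$, over the lines passing within $300\rho$ of $z$, and $0$ if there are none. By Claim \ref{crude},
\begin{equation}\label{error}
\sum_\rho\int E_\rho^2\le n^{-10\Gamma}\nu.
\end{equation}

\subsection{Proof of Claim \ref{square}}

Fix $z\notin Z$ and $\rho$, and choose the vertical grid so that $y$ is central in $K$. Let
\[
V_*=\sum_B\big(\cala(B)^2+\cala^0(B)^2+\Delta(B)^2\big),
\]
the sum being over the pruned tree. By the Sobolev inequality, the thin parallelograms contribute at most $C\cala(\text{root})\le CV_*^{1/2}$ to $|\psi_\rho*G(z)|$. In view of Claim \ref{ends} and \eqref{error}, it suffices to prove
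\begin{equation}\label{goal}
V_*\le n^{1/100}\Big(\sum_B\cala^0(B)^2+\sum_B\Delta(B)^2+n^{\Gamma+1}E_\rho(z)^2\Big).
\end{equation}
We may assume $V_*>0$. By (a), the heavy nodes split into $C^d$ families in which the intervals $100B$ are disjoint. So by Claim \ref{count} there are at most $n^{\Gamma+1}$ heavy nodes.

Let $\vartheta^2=E_\rho(z)^2+n^{-\Gamma-3}V_*$. Starting from the leaves, define
\begin{align*}
c(B)&=\cala^0(B)^2+\Delta(B)^2+\vartheta^2\one_{B\text{ heavy}},&
\mathfrak m(B)&=c(B)+\sum_{B'\text{ child}}\mathfrak m(B'),\\
V_i(B)&=c(B)+\sum_{B'\text{ child at a step}\ \ge i}V(B'),&
V(B)&=16\big(V_0(B)+\cala(B)^2\big).
\end{align*}
Then $V_*\le V(\text{root})\le n^{\Gamma+4}\vartheta^2$. If $B$ is not heavy, then $V(B)=32\mathfrak m(B)$. We will show that
\begin{equation}\label{ratio}
V(\text{root})\le n^{1/200}\,\mathfrak m(\text{root}).
\end{equation}
This gives \eqref{goal}, since the term $n^{-2}V_*$ in $\mathfrak m(\text{root})$ can be absorbed on the left. We may assume the root is heavy.

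\medskip\noindent\emph{Step 1: choosing a path.}
Let $B$ be a heavy node of generation $j$, and let $\varphi$ be adapted to it. Write
\[
\varphi=\varphi(1-\chi_1)+\sum_{1\le i<i(B)}\varphi(\chi_i-\chi_{i+1})+\varphi\chi_{i(B)}.
\]
In the $i$th term of the sum, replace $\varphi$ by the constant $\varphi(\theta_{i(B)})$. The error is $O(b^{-i})$ times a function of the kind in (c). Therefore
\[
\cala(B)\lesssim V_0(B)^{1/2}+\Big\|\sum_{1\le i<i(B)}P_z[\chi_i-\chi_{i+1}]\Big\|_{2j+1}.
\]
Split the steps $0\le i<i(B)$ into the intervals $T^l=\{i:2^{-l-1}<V_i(B)/V_0(B)\le2^{-l}\}$. For nonempty $T^l$, define $\tau_l$ by
\[
\Big\|\sum_{i\in T^l,\ i\ge1}P_z[\chi_i-\chi_{i+1}]\Big\|_{2j+1}=\tau_l\big(2^{-l}V_0(B)\big)^{1/2}.
\]
Choose $l$ to maximize $2^{-l/4}(1+\tau_l)$, and write $T=T^l$ and $\tau(B)=\tau_l$. Since $T^0$ is nonempty, $2^{l/4}\le1+\tau(B)$. Summing a geometric series,
\[
V(B)\lesssim2^{-l/2}(1+\tau(B))^2V_0(B)\lesssim(1+\tau(B))^4\,V_{\max T}(B).
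\]
If every child $B'$ at a step $\ge\max T$ has $V(B')\le32\mathfrak m(B')$, we stop; in this case $V_{\max T}(B)\le32\mathfrak m(B)$. Otherwise we pass to the child at such a step with the largest ratio $V(B')/\mathfrak m(B')$. This child is heavy, and its ratio is at least $V_{\max T}(B)/\mathfrak m(B)$.

Starting at the root, we obtain a path of at most $d+1$ heavy nodes such that
\begin{equation}\label{product}
V(\text{root})\le C^d\,\mathfrak m(\text{root})\prod_{B\text{ on the path}}(1+\tau(B))^4.
\end{equation}

\medskip\noindent\emph{Step 2: one line sees the whole path.}
At each node of the path, let $i'$ be the step of the next node. At the last node let $i'=i(B)-1$. In all cases $i'\ge\max T$. At the last node, $(z,B_{i'})$ is a seed. Let $\ell$ be a chosen line serving it, and let $\theta$ be its slope.

At every node of the path, $|\theta-\theta_{i'}|\le100\alpha_{i'}$. Hence $|\theta-\theta_i|\le\alpha_i/10$ for $1\le i<i'$, and (c) applies to $\chi_i-\chi_{\theta,\alpha_i}$ for these $i$. For $1\le i\le i'-2$ we also have $A^\ell_{\alpha_i}\subset\frac92B_i\setminus\frac52B_{i+1}$, and $\ell$ uses both intervals $J\ni x$ of length $\rho/\alpha_i$. For these $J$, the two values $Y_J(x)$ add up to $U'_{\alpha_i}(x)$.

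Index the scales by $\alpha=b^t$. The steps $i'+2,i'+1,\dots,1$ at the nodes of the path, read from the last node up to the root, run through consecutive values of $t$. At each node, omit the steps $i\ge i'-1$; there are at most four. Divide the others into two blocks: first those with $i\ge\min T$, then the rest. At a node of generation $j$, give both blocks the index $2j+2$.

By Claim \ref{tile} with $z_0=z$, and by (c), the sums of $a_{t,2j+2}^2$ over the two blocks are at most $C_1^22^{-l}V_0(B)$ and $C_1^2V_0(B)$, for a constant $C_1\ge1$. For the first block, let $\lambda$ be the least power of two that is at least $C_1(2^{-l}V_0(B))^{1/2}$. For the second, take twice the least power of two that is at least $C_1V_0(B)^{1/2}$.

These numbers increase strictly, because the next node $B'$ satisfies $2^{-l}V_0(B)\ge V(B')\ge16V_0(B')$. They lie between $\vartheta>E_\rho(z)$ and $n^{\Gamma_1}\vartheta$. So for each horizontal grid we have a chain at $x$, and its oscillation is $O(\log n)$ by Lemma \ref{chain}.

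It remains to compare $\tau(B)$ with these chains. In the sum defining $\tau(B)$, drop the at most two terms with $i>i'-2$. The remaining multipliers telescope. Replace the two resulting cutoffs $\chi_i$ by $\chi_{\theta,\alpha_i}$. By (c), these changes cost $O((2^{-l}V_0(B))^{1/2})$. Moving the base point from $z$ to $(x,\ell(x))$ raises the index of the seminorm by one, and turns the sum into $\sum X_{\alpha_i}(x)$ over a subinterval of the first block. By Claim \ref{tile}, replacing each $X_{\alpha_i}$ by $U'_{\alpha_i}$ costs at most $\Delta(B)\le(2^{-l}V_0(B))^{1/2}$ in total.

So $\tau(B)$ is at most a constant times $1$ plus the terms of the two oscillations that come from the first block. Hence $\sum\tau(B)\lesssim\log n$ along the path. By the inequality of arithmetic and geometric means, the product in \eqref{product} is at most $(C/\eta)^m$. This proves \eqref{ratio}, and with it Claim \ref{square} and estimate \eqref{lq}.

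\section{Proofs of Lemmas \ref{vertical} and \ref{chain}}\label{rest}

\begin{proof}[Proof of Lemma \ref{vertical}]
Let $\mathbb E^K_l$ average over the $2^l$ grid subintervals of $K$ of length $2^{-l}|K|$, and let $d_{K,l}=\|(\mathbb E^K_{l+1}-\mathbb E^K_l)g_K\|_2$. The Haar expansion of a Lipschitz function gives $|K|^{1/2}\gamma(g_K,K)\lesssim\sum_l2^{-l}d_{K,l}$. Hence
\[
|K|\gamma(g_K,K)^2\lesssim\sum_l2^{-3l/2}d_{K,l}^2.
\]
Fix $l$ and put $T=2^{l+1}t$. Let $\Psi(s)=s^2$ on $[0,T]$, continued linearly with slope $2T$. Put
\[
B_K=\int_K\big(2T\,\mathbb E^K_lg_K-\Psi(\mathbb E^K_lg_K)\big).
\]
The function $2Ts-\Psi(s)$ is nonnegative, nondecreasing and concave. So $B_K\ge B_{K_1}+B_{K_2}$, where $K_1,K_2$ are the halves of $K$. If $\int_Kg_K\le t|K|$, then $\mathbb E^K_{l+1}g_K\le T$, and this improves to $B_K\ge B_{K_1}+B_{K_2}+d_{K,l}^2$. The sum of $d_{K,l}^2$ over such $K$ is therefore at most $2^{l+2}t\int g_{K_0}$. Now sum in $l$.
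\end{proof}

\begin{proof}[Proof of Lemma \ref{chain}]
We use Burkholder's inequality \cite{Bu}, combined with Doob's. For a Hilbert-valued martingale with maximal function $M^*$ and square function $S$, it says that $\|M^*\|_q\le Cq\|S\|_q$ for $q\ge2$. In particular, on a probability space, $S\le\lambda$ implies $\mathbb E\exp(cM^*/\lambda)\le2$.

Let $\mathbb E_t$ average over the intervals $J_t$, and put $Y^l_t=b^l(\mathbb E_{t+l+1}-\mathbb E_{t+l})Y_t$. Then $Y_t=\sum_{l\ge0}b^{-l}Y_t^l$ and $\|Y^l_t\|_j\le a_{t,j}$. For fixed $l$, the $Y^l_t$ are martingale differences and the $a_{t,j}$ are predictable. Let $\Sigma^2=\sum_ta_{t,j_*}^2$.

Fix a power of two $\lambda$. Let $\sigma_0$ be the first time at which $\sum_{t\le\sigma_0}a_{t,j_*}^2>n^{-2\Gamma_1}\lambda^2$. Let $\sigma_{q+1}$ be the first time at which $\sum_{\sigma_q<t\le\sigma_{q+1}}a_{t,j_*}^2>\lambda^2$. Times that do not exist are $+\infty$.

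A \emph{pattern} consists of an integer $0\le q\le n^{2\Gamma_1}$ and sequences $(j_i)$, $(\lambda_i)$ as in a chain, with $\lambda_1=\lambda$. Since $p\le1+\Gamma_1\log_2n$ and the sequences are monotone, there are at most $n^C$ patterns.

A pattern determines successive \emph{stages}. Stage $0$ is $(\sigma_q,\sigma_{q+1})$, with $j_0=j_*$, $\lambda_0=\lambda$ and $\varrho_0=\sigma_{q+1}$. For $i\ge1$, stage $i$ is $[\varrho_{i-1}+4,\varrho_i)$, where $\varrho_i$ is the first time at which the sum of $a_{t,j_i}^2$, started at $\varrho_{i-1}+4$, exceeds $\lambda_i^2$. The stages are predictable. Let $\tau_i$ be the largest seminorm $\|\cdot\|_{j_i}$ of a partial sum of the $Y_t$ within stage $i$, divided by $\lambda_i$.

Condition on the interval $J_{\sigma_0}$. For each $l$, successive conditioning shows that the quantities formed with $Y^l_t$ in place of $Y_t$ satisfy $\mathbb E\exp(c\sum_i\tau_i)\le2^{p+1}$. By convexity the same holds for $Y_t$, with a smaller $c$. Hence, for $C_2$ large, the set where $\sum\tau_i>C_2\log n$ for some pattern has measure at most
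\[
n^{-4\Gamma_1}|\{\Sigma>n^{-\Gamma_1}\lambda\}|.
\]
By the case $q=4$ of Burkholder's inequality, the set where some sum $\sum_{t\le t'}Y_t$ with $t'<\sigma_0$ has $\|\cdot\|_{j_*}$ greater than $\lambda$ has measure at most
\[
C\lambda^{-4}\int\min(\Sigma,n^{-\Gamma_1}\lambda)^4.
\]
Let $H_\lambda$ be the union of these two sets. Then $\sum_\lambda\lambda^2|H_\lambda|\le Cn^{-2\Gamma_1}\int\Sigma^2$. So
\[
E=n^{-\Gamma_1}\Sigma+\sup_\lambda\lambda\one_{H_\lambda}
\]
has the required $L^2$ bound.

Now take a chain at $x$ with $\lambda=\lambda_1>E(x)$, so that $x\notin H_\lambda$. Let $q$ be the last index with $\sigma_q\le t_1'$, or $0$ if there is none. Then $q\le\Sigma^2/\lambda^2\le n^{2\Gamma_1}$, so $q$ and the chain determine a pattern. We have $\varrho_0>t_1'$. By induction, stage $i$ starts no earlier than $t_i'$, and hence $\varrho_i\ge t_i''$.

Thus $T_i$ is covered by the times before $\sigma_0$, by the stages $0,\dots,i$, and by the skipped times, namely $\sigma_q$ and the four times following each stage. The times before $\sigma_0$ contribute at most $2$ to the $i$th term of the oscillation. Stage $i'\le i$ contributes at most $2\tau_{i'}\lambda_{i'}/\lambda_i$, since $j_{i'}\ge j_i$. Each of the $O(p)$ skipped times lies in at most one $T_i$, and contributes at most $1$ there. The $\lambda_i$ grow geometrically, so the oscillation is $O(p+\sum\tau_i)=O(\log n)$.
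\end{proof}

\end{document}
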